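# Stable Kneser hypergraphs: the chromatic number up to one, and fair splitting of paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ziegler, Alon–Drewnowski–Łuczak and Meunier conjectured that the $s$-stable $r$-uniform Kneser hypergraph has chromatic number $\lceil (n-s(k-1))/(r-1)\rceil$ for $r\le s$. We prove that this formula is correct to within one colour for all parameters. For $r\ge3$ we prove it exactly outside $o(r)$ residue classes of $n$ modulo $r-1$, and outside a single class when $r$ is a prime power. For $r=2$ and odd $s$ we prove it whenever $n-sk$ is even. We settle the path version of the conjecture completely, and we prove the Alishahi–Meunier conjecture on fair splittings of paths.

## 1. Introduction

For a family $\mathcal F$ of nonempty sets, the Kneser hypergraph $\mathrm{KG}^r(\mathcal F)$ has vertex set $\mathcal F$, and its edges are the collections of $r$ pairwise disjoint members. Write $\chi_r(\mathcal F)$ for its chromatic number.

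For $0\le d\le s-1$, let $\mathcal A_d(n,k,s)$ be the family of sets $\{a_1<\dots<a_k\}\subseteq[n]$ with
$$a_{i+1}-a_i\ge s\quad(1\le i<k),\qquad a_1+n-a_k\ge s-d .$$
The members of $\mathcal A_0$ are the *$s$-stable* sets of the $n$-cycle. The members of $\mathcal A_{s-1}$ are the $s$-stable sets of the path, also called *almost $s$-stable*.

Lovász [Lo] proved that $\chi_2\binom{[n]}k=n-2k+2$, and Schrijver [Sc] showed that the $2$-stable sets already need this many colours. Alon, Frankl and Lovász [AFL] proved that $\chi_r\binom{[n]}k=\lceil (n-r(k-1))/(r-1)\rceil$. The following common generalization was conjectured for $r=s$ by Ziegler [Zi] and by Alon, Drewnowski and Łuczak [ADL], and in general by Meunier [M1].

**Stable Kneser conjecture.** For $r\ge 2$ and $n\ge\max(r,s)k$,
$$\chi_r(\mathcal A_0(n,k,s))=\left\lceil\frac{n-\max(r,s)(k-1)}{r-1}\right\rceil .$$

### Previous results

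* **$r=s$.** The conjecture is known when $r$ is a power of two [ADL].
* **$s<r$.** After work of Meunier [M1] and Alishahi–Hajiabolhassan [AH], Frick [Fr] proved it for $s=2$, for most cases with $s=3$, and for prime powers $r>6s-6$. Later approximations reach $s$ of about $r/2$ [ACCFS, AJ]. Liu, Turevskii, Wang and Yan [LTWY] treat fixed $k$ and large $n$, with $r$ linear in $n$ and $s/r$ small.
* **$s>r\ge 3$.** Only special families are known; see Daneshpajouh [Da].
* **$r=2$.** It is known for even $s$ [C1], for $s\ge4$ and $n\ge 2s(k-1)+2$ [Jo], for $n=sk+1$ [M1], and for $k=2$ [DMM]. For $s=3$ it is known when $k=3$ or $n\ge k^3+3k^2$ [CPZ], and in general to within one colour [DO].
* **The path version.** It is known for $s=2$ [M1] and for $r=2$ [C2].

### New results

For $2\le r\le s$, put $\delta(r,s)=1$ if the interval $[r,s]$ contains a prime power, or if $r=s$ has at most one odd prime divisor. Otherwise put $\delta(r,s)=2s/q-1$, where $q$ is the largest prime power dividing $s$. We check in Section 5 that $\delta\le r-1$, and that $\delta=o(r)$ as $r\to\infty$, uniformly in $s$.

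**Theorem 1.** Let $2\le r\le s$, $k\ge1$, $n\ge sk$ and $\delta(r,s)\le d\le s-1$. Then
$$\chi_r(\mathcal A_d(n,k,s))=\left\lceil\frac{n-s(k-1)}{r-1}\right\rceil .$$

In particular the path version holds for all $r\le s$. By inclusion and [AFL], it then holds for $s<r$ too. When $r$ is a prime power, Theorem 1 differs from the conjecture only in that one of the $k$ cyclic gaps may equal $s-1$.

**Theorem 2.** Let $2\le r\le s$, $k\ge 1$ and $n\ge sk$. Put $L=n-s(k-1)$ and $\delta=\delta(r,s)$. Then
$$\left\lceil\frac{L-\delta}{r-1}\right\rceil\le\chi_r(\mathcal A_0(n,k,s))\le\left\lceil\frac{L}{r-1}\right\rceil .$$
Thus the conjectured value is correct to within one, and it is exact unless $L\equiv1,\dots,\delta\pmod{r-1}$. Moreover, the conjecture holds for all $n$ and $k$ whenever $s\le r-\delta(r,r)$.

For example, suppose $r$ has at most one odd prime divisor. Then the conjecture holds for every $s<r$, and it holds for $s=r$ whenever $n\not\equiv k\pmod{r-1}$.

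**Theorem 3.** If $s\ge3$ is odd and $n-sk\ge0$ is even, then $\chi_2(\mathcal A_0(n,k,s))=n-s(k-1)$.

**Theorem 4.** Let $q\ge2$, and partition the vertices of a path into sets $V_1,\dots,V_t$, each of size at least $q-1$. Then there are pairwise disjoint $q$-stable sets $S_1,\dots,S_q$ of the path such that:

1. they cover all but exactly $q-1$ vertices of each $V_j$;
2. their sizes differ by at most one;
3. for each $j$, the numbers $|S_i\cap V_j|$ differ by at most one.

It follows that $|S_i\cap V_j|\ge\lfloor(|V_j|+1)/q\rfloor-1$. This proves the conjecture of Alishahi and Meunier [AM], who established it when $q$ is a power of two. Versions with stability about $q/6$ were obtained in [BCFPS].

Section 8 also strengthens, for the usual Kneser hypergraphs, the colourful theorem of Meunier [M2] from which this work started. We do not prove the full cyclic conjecture: for $r\le s$, the cases left open by Theorems 2 and 3 have an uncertainty of one colour.

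**Method.** We build $s$ disjoint stable sets in $k$ rounds. In each round, every set receives one point of a block of $s$ consecutive integers. Skipping points between rounds allows the order of the sets to change. We show that the space of such schedules is highly connected, even when each schedule must close up cyclically.

## 2. Topological tools

"$(-1)$-connected" means nonempty, and "$j$-connected" is vacuous for $j\le-2$. A poset is identified with its order complex. We use two standard facts [Bj].

* **Gluing.** If two subcomplexes are $j$-connected and their intersection is $(j-1)$-connected, then their union is $j$-connected.
* **Joins.** For $i,j\ge-2$, the join of an $i$-connected complex and a $j$-connected complex is $(i+j+2)$-connected.

We also need Volovikov's form [Vo] of Dold's theorem. We recall its proof.

**Lemma 5.** Let $G=(\mathbb Z/p)^e$ with $p$ prime. Let $E\to X$ be an equivariant map of finite $G$-complexes. If $E$ is $(m-1)$-connected, $m\ge 0$, and $X$ has no $G$-fixed point, then $\dim X\ge m$.

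*Proof.* The case $m=0$ is trivial. Suppose $m\ge1$ and $\dim X<m$, and use $\mathbb F_p$ coefficients. Since $X^G=\emptyset$, the localization theorem [Hs, Ch. IV] gives a nonzero class $\alpha\in H^*(BG)$ that vanishes in $H_G^*(X)$.

The Borel spectral sequence of $X$ lives in rows $0,\dots,m-1$, so $\alpha$ vanishes in its term $E_{m+1}^{*,0}=E_\infty^{*,0}$. In the spectral sequence of $E$, rows $1,\dots,m-1$ are zero, so its term $E_{m+1}^{*,0}$ is $H^*(BG)$. This contradicts naturality. ∎

For a family $\mathcal F$, let $H_s(\mathcal F)$ be the space of $s$-tuples $(\mu_1,\dots,\mu_s)$ of probability measures on $\mathcal F$ such that, for $i\ne j$, every set in the support of $\mu_i$ is disjoint from every set in the support of $\mu_j$. This is Lovász's complex $\mathrm{Hom}(K_s,\mathrm{KG}^2(\mathcal F))$. Its cells are products of simplices, indexed by the tuples of supports. The symmetric group $\mathfrak S_s$ acts by permuting the measures.

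## 3. A highly connected complex of permutations

For $c\in\mathbb Z$, let $P_c$ be the set of vectors in $\mathbb Z^s$ whose entries are $c+1,\dots,c+s$ in some order. Order $P=\bigcup_cP_c$ coordinatewise. For $x\in P_c$ put
$$\operatorname{rk}x=c,\qquad \operatorname{pos}x=x_1-c\in[s].$$
Comparing coordinate sums shows that $x<y$ implies $\operatorname{rk}x<\operatorname{rk}y$. Write $\mathbf 1=(1,\dots,1)$, and let $e_i$ denote the unit vectors.

For $M\ge1$, let $B(s,M)$ be the simplicial complex on $P_0\cup\dots\cup P_{M-1}$ whose faces are the chains
$$x^0<\dots<x^j\qquad\text{with}\qquad x^j\le x^0+M\mathbf 1 .$$
Equivalently, its faces correspond to the chains of $P$ that are invariant under translation by $M\mathbf 1$. The definition is analogous to Bestvina's complex for Artin groups [Be]. The group $\mathfrak S_s$ acts by permuting coordinates.

**Theorem 6.** $B(s,M)$ is $(M-2)$-connected.

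We first prove a lemma about intervals. Fix $2\le b\le s$ and let $\Omega=\{z\in P:\operatorname{pos}z<b\}$. This set is nonempty and invariant under translation by $\mathbf 1$. So for $v\in\mathbb Z^s$ we may define
$$\rho(v)=\max\{\operatorname{rk}z: z\in\Omega,\ z\le v\}.$$

**Lemma 7.** Let $x\in P$ have $\operatorname{pos}x=b$. For every $v\in\mathbb Z^s$ with $v\ge x$, the poset
$$I(v)=\{z\in\Omega:x\le z\le v\}$$
is $(\rho(v)-\operatorname{rk}x-2)$-connected.

*Proof.* We use induction on $\sum_i(v_i-x_i)$. Put $\rho=\rho(v)$. We may assume $\rho>\operatorname{rk}x$, since otherwise the claim is vacuous.

Let $u=(\rho+b-1,\rho+s,\dots,\rho+s)$. Then $x\le u$, and every $z\in\Omega$ with $z\le v$ satisfies $z\le u$. Replacing $v$ by the coordinatewise minimum of $v$ and $u$ therefore changes neither $I(v)$ nor $\rho(v)$. By induction we may assume $v\le u$. Choose $z\in\Omega$ of rank $\rho$ with $z\le v$.

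Suppose first that the entries of $v$ are distinct. They are at most $\rho+s$, so their sum is at most that of $z$. Hence $v=z$. Then $I(v)$ has a greatest element and is contractible.

Now suppose $v_i=v_j$ with $i\ne j$. Let $z'$ be obtained from $z$ by exchanging entries $i$ and $j$. It has rank $\rho$ and satisfies $z'\le v\le u$, so $z'\in\Omega$. At least one of $z,z'$ is $\le v-e_i$, and at least one is $\le v-e_j$. Also $z-\mathbf 1\le v-e_i-e_j$. Thus
$$\rho(v-e_i)=\rho(v-e_j)=\rho,\qquad \rho(v-e_i-e_j)\ge\rho-1 .$$
Since elements of $P$ have distinct entries,
$$I(v)=I(v-e_i)\cup I(v-e_j),\qquad I(v-e_i)\cap I(v-e_j)=I(v-e_i-e_j).$$
These subposets are downward closed in $I(v)$, so the same identities hold for their order complexes.

If $v_i=x_i$, then $v_j>x_j$ because $x_i\ne x_j$. In this case $I(v)=I(v-e_j)$, and induction applies. The case $v_j=x_j$ is symmetric. Otherwise $v-e_i-e_j\ge x$, so induction applies to all three posets, and gluing finishes the proof. ∎

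*Proof of Theorem 6.* We use induction on $s$. The complex $B(1,M)$ is a simplex. For $s\ge2$, let $B_b$ be the subcomplex induced by the vertices with $\operatorname{pos}\le b$. Deleting the first coordinate and subtracting $1$ from the others identifies $B_1$ with $B(s-1,M)$. It suffices to show that if $B_{b-1}$ is $(M-2)$-connected, then so is $B_b$.

Let $\sigma=\{x^0<\dots<x^j\}$ be a face all of whose vertices have $\operatorname{pos}=b$. Put
$$L_\sigma=\{\tau\in B_{b-1}:\sigma\cup\tau\in B(s,M)\}.$$
We obtain $B_b$ from $B_{b-1}$ by adding the contractible complexes $\sigma*L_\sigma$ in order of increasing $\dim\sigma$. Each is attached along $\partial\sigma*L_\sigma$. By gluing, it is enough to show that $\partial\sigma*L_\sigma$ is $(M-3)$-connected.

Set $x^{j+1}=x^0+M\mathbf 1$ and $\ell_a=\operatorname{rk}x^{a+1}-\operatorname{rk}x^a$, so that $\sum_{a=0}^j\ell_a=M$. The description of faces as periodic chains gives
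$$L_\sigma\cong I_0*\dots*I_j,\qquad I_a=\{z\in\Omega:x^a\le z\le x^{a+1}\}.$$

In $x^{a+1}$, exchange the first entry with the entry that is smaller by one, and then subtract $\mathbf 1$. The resulting vector lies in $\Omega$ and is $\le x^{a+1}$. So $\rho(x^{a+1})\ge\operatorname{rk}x^{a+1}-1$, and Lemma 7 shows that $I_a$ is $(\ell_a-3)$-connected.

Consequently $L_\sigma$ has connectivity at least $\sum_a(\ell_a-1)-2=M-j-3$. Since $\partial\sigma$ is $(j-2)$-connected, $\partial\sigma*L_\sigma$ is $(M-3)$-connected. ∎

## 4. From permutations to disjoint stable sets

**Proposition 8.** Let $s\ge2$, $k,M\ge1$ and $N=sk+M$. There is a continuous $\mathfrak S_s$-equivariant map
$$\Psi:B(s,M)\times\mathbb R\to H_s(\mathcal A_0(N,k,s))$$
such that $\Psi(\cdot,0)$ takes values in $H_s(\mathcal A_1(N-1,k,s))$.

*Proof.* **Step 1: one round.** Let $C$ be the complex of $s$-tuples of finitely supported probability measures on $\mathbb Z$ with pairwise disjoint supports. For $x\le x'$ in $P$, let $C(x,x')$ consist of the tuples whose $j$-th measure is supported in $[x_j,x'_j]$ for every $j$.

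The space $C(x,x')$ is contractible. To see this, take the indices $j$ in increasing order of $x_j$, and move the $j$-th measure linearly to the point mass at $x_j$. No other measure uses $x_j$ at that stage: the earlier ones sit at smaller points, and the later ones are supported on larger points.

The group $\mathfrak S_s\times\mathbb Z$ acts on $P$ and on $C$ by permutation and translation, and it permutes the nonempty finite chains of $P$ freely. Extending over one orbit of simplices at a time, in order of dimension, we obtain an equivariant map $\varphi$ from the order complex of $P$ to $C$ such that
$$\varphi(\text{the simplex }x^0<\dots<x^l)\subseteq C(x^0,x^l).\tag{1}$$

**Step 2: $k$ rounds.** Let $y=\sum_a t_ax^a$ be a point of $B(s,M)$ in barycentric coordinates, with $x^0<\dots<x^l$. Define $\gamma_y:\mathbb R\to P$ as follows. On $[0,k)$ it takes the values $x^0,\dots,x^l$ in turn, on half-open intervals of lengths $kt_0,\dots,kt_l$. Extend it by
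$$\gamma_y(\theta+k)=\gamma_y(\theta)+M\mathbf 1 .$$
By the definition of $B(s,M)$, the function $\gamma_y$ is nondecreasing.

Let $y_\theta$ be the distribution of the values of $\gamma_y$ on $[\theta,\theta+1)$. This is a point of the order complex of $P$. It depends continuously on $(y,\theta)$, because $\gamma_y$ takes each value on a possibly empty interval whose endpoints are affine functions of $y$.

For $j\in[s]$, take independent random integers $\xi_1,\dots,\xi_k$, where $\xi_i$ has law $\varphi(y_{\theta+i-1})_j$. Put
$$a_i=\xi_i+s(i-1).$$
Define $\Psi(y,\theta)_j$ to be the law of the set $\{a_1,\dots,a_k\}$ reduced modulo $N$. This construction is continuous and equivariant.

**Step 3: stability and disjointness.** Put $z^i=\gamma_y(\theta+i)$ and $c_i=\operatorname{rk}z^i$. By (1), $z_j^{i-1}\le\xi_i\le z^i_j$. Hence
$$\xi_1\le\dots\le\xi_k\le\xi_1+M .$$
This gives $a_{i+1}-a_i\ge s$ and $a_1+N-a_k\ge s$. So every outcome is an $s$-stable $k$-set of the $N$-cycle.

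Moreover, $a_i$ lies in the integer interval
$$J_i=[\,c_{i-1}+s(i-1)+1,\ c_i+si\,],$$
which does not depend on $j$. The intervals $J_1,\dots,J_k$ partition a set of $N$ consecutive integers. Within one $J_i$, outcomes for different $j$ are distinct, because $\varphi$ takes values in $C$. Thus the sets obtained for different $j$ are disjoint modulo $N$.

Finally let $\theta=0$. Only ranks $0,\dots,M-1$ occur on $[0,k)$, so (1) gives $1\le\xi_i\le M-1+s$. Therefore $1\le a_i\le N-1$, and every outcome lies in $\mathcal A_1(N-1,k,s)$. ∎

Taking $M=m+1$ and applying Theorem 6 gives our main tool.

**Corollary 9.** If $n=sk+m$ with $m\ge0$, then a finite $(m-1)$-connected $\mathfrak S_s$-complex maps equivariantly to $H_s(\mathcal A_1(n,k,s))$.

## 5. Proofs of Theorems 1 and 2

Suppose $\mathcal F$ is coloured with $t$ colours, and let $\nu_i$ be the largest number of pairwise disjoint members of colour $i$. Pushing measures forward along the colouring gives an equivariant map
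$$H_s(\mathcal F)\to X.\tag{2}$$
Here $X$ is the complex of $s$-tuples of probability measures on $[t]$ in which each colour $i$ lies in at most $\nu_i$ supports. A cell with supports $C_1,\dots,C_s$ has dimension $\sum_j(|C_j|-1)$, so
$$\dim X\le\sum_i\nu_i-s.\tag{3}$$

**Proposition 10.** Let $q\le s$ be a prime power and let $n\ge sk$. If a colouring of $\mathcal A_1(n,k,s)$ has $\nu_i<q$ for all $i$, then $\sum_i\nu_i\ge n-s(k-1)$.

*Proof.* Let an elementary abelian group of order $q$ act regularly on the first $q$ coordinates and fix the others. A fixed point of $X$ would have some colour in $q$ supports, so there is none. Corollary 9, Lemma 5 and (3) give $\sum_i\nu_i-s\ge n-sk$. ∎

We record an arithmetic fact. Every interval $[2s/3,s]$ with $s\ge2$ contains a prime power. For $s<30$ this holds by inspection. For $s\ge30$ it follows from Nagura's theorem [Na] that there is a prime between $x$ and $6x/5$ for $x\ge25$.

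Suppose that $[r,s]$ contains no prime power, and write $s=gq$, where $q$ is the largest prime power dividing $s$. Then $q\ge3$, and so
$$g\le s/3,\qquad r>2s/3.\tag{4}$$
Thus $2g-1<r-1$ and $2g<3r/q$. Since $q\to\infty$ as $s\to\infty$, this proves the claims about $\delta$ in the introduction.

*Proof of Theorem 1.* Colouring $A$ by $\lceil\min A/(r-1)\rceil$ gives the upper bound.

The family $\mathcal A_d(n,k,s)$ grows with both $n$ and $d$. For $n\ge sk$ it contains the $s$ disjoint sets
$$\{j,j+s,\dots,j+(k-1)s\},\qquad j\in[s].\tag{5}$$
For the lower bound, we must find $r$ disjoint members of one colour in any $t$-colouring with $n>s(k-1)+t(r-1)$. Steps 2–4 adapt the product reduction of [AFL, ADL]. They use the following identity: if $s=gb$ and $K=b(k-1)+t(b-1)+1$, then
$$s(k-1)+t(s-1)=g(K-1)+t(g-1).\tag{6}$$

**Step 1: $[r,s]$ contains a prime power, and $d=1$.** If all $\nu_i\le r-1$, Proposition 10 gives $t(r-1)\ge n-s(k-1)$, a contradiction.

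**Step 2: the path version for $r=s$.** We claim that for every $s\ge 2$ and $n>s(k-1)+t(s-1)$, every $t$-colouring of the $s$-stable $k$-sets of the path $[n]$ has $s$ disjoint sets of one colour. For prime $s$ this follows from Step 1.

Let $s=gb$, assume the claim for $g$ and $b$, and take $K$ as in (6). Regard each $g$-stable $K$-set $D$ as a path, in its natural order. Its $b$-stable subsets are $s$-stable in $[n]$. So $D$ contains $b$ disjoint $s$-stable $k$-sets of one colour; give $D$ that colour. By (6), there are $g$ disjoint sets $D$ of one colour. This proves the claim.

**Step 3: $r=s=gb$, with $g$ an odd prime power, $b\ge2$ a power of two, and $d=1$.** Take $K$ as in (6), and regard each $D\in\mathcal A_1(n,K,g)$ as a $K$-cycle. Its $b$-stable $k$-subsets belong to $\mathcal A_1(n,k,s)$. The stable Kneser conjecture holds for uniformity and stability both equal to $b$ [ADL]. Hence $b$ of these subsets are disjoint and have one colour. Give $D$ that colour, and apply Step 1 to $\mathcal A_1(n,K,g)$, using (6).

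**Step 4: $[r,s]$ contains no prime power.** Write $s=gq$ as in (4), and let $d=2g-1$. By (5) we may assume $t\ge2$. By monotonicity we may assume $n=s(k-1)+t(r-1)+1$.

Extend the path $[n]$ by $u=t(s-r)$ new points, and divide them into sets $U_1,\dots,U_t$ of size $s-r$. Put $K=q(k-1)+t(q-1)+1$. By (6),
$$n+u=g(K-1)+t(g-1)+1.$$
By (4), $2(s-r)\le s-g$. Hence $u\le(t-1)(s-g)=g(t-1)(q-1)$.

Let $D$ be a $g$-stable $K$-set of the path $[n+u]$, and put $D_0=D\cap[n]$. At most $\lceil u/g\rceil\le(t-1)(q-1)$ points of $D$ are new, so $|D_0|\ge qk$.

Number $D_0$ in increasing order. Each member $\{i_1<\dots<i_k\}$ of $\mathcal A_1(|D_0|,k,q)$ then selects a subset $\{a_1<\dots<a_k\}$ of $D_0$. Its consecutive gaps are at least $gq=s$, and
$$a_1+n-a_k\ge1+g(i_1-1)+g(|D_0|-i_k)\ge1+g(q-2)=s-d .$$
So it lies in $\mathcal A_d(n,k,s)$. This induces a colouring of $\mathcal A_1(|D_0|,k,q)$; call its matching numbers $\nu_i(D)$.

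Some colour $i$ satisfies
$$\nu_i(D)+|D\cap U_i|\ge q.\tag{7}$$
Indeed, otherwise Proposition 10 applies and gives
$$t(q-1)\ge\sum_i\bigl(\nu_i(D)+|D\cap U_i|\bigr)\ge K-q(k-1)=t(q-1)+1 .$$

Give $D$ a colour satisfying (7). By Step 2, there are $g$ disjoint sets $D$ with the same colour $i$. Summing (7) over them, we find at least $gq-|U_i|=r$ disjoint members of $\mathcal A_d(n,k,s)$ of colour $i$. ∎

*Proof of Theorem 2.* The upper bound is as before. We have
$$\mathcal A_\delta(n-\delta,k,s)\subseteq\mathcal A_0(n,k,s).$$
If $n-\delta\ge sk$, Theorem 1 gives the lower bound. Otherwise $L-\delta<s$, and the sets (5) give it.

Finally, suppose $s\le r-d$ with $d=\delta(r,r)$. Then $\mathcal A_d(n,k,r)\subseteq\mathcal A_0(n,k,s)\subseteq\binom{[n]}k$. The outer two families have the same $\chi_r$, by Theorem 1 and [AFL]. ∎

## 6. Graphs: proof of Theorem 3

Here we use the parameter $\theta$ of Proposition 8 to gain the last colour.

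Let $m=n-sk$. The case $m=0$ follows from (5), so let $m\ge2$ be even. Suppose that $\mathrm{KG}^2(\mathcal A_0(n,k,s))$ has a proper colouring with $m+s-1$ colours. Then all $\nu_i\le1$. The complex $X$ in (2) has dimension at most $m-1$, and the transposition $(1\,2)$ acts freely on it. Hence $X$ maps equivariantly to $S^{m-1}$ with the antipodal action.

Let $\Sigma\subseteq B(s,m)$ be the subcomplex induced by the vertices
$$x_c^+=(1,2,3,\dots,s)+c\mathbf 1,\qquad x_c^-=(2,1,3,\dots,s)+c\mathbf 1\qquad(0\le c<m).$$
Any set of these vertices with distinct ranks is a face. So $\Sigma$ is the boundary of the $m$-dimensional cross-polytope, and $(1\,2)$ acts on it antipodally.

Apply Proposition 8 with $M=m$, and compose with (2) and the map $X\to S^{m-1}$. We obtain
$$F:\Sigma\times\mathbb R\to S^{m-1}.$$
The map $f=F(\cdot,0)$ commutes with the antipodal maps, so it has odd degree by Borsuk's theorem.

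Let $R$ be the automorphism of $\Sigma$ given by $x_c^\pm\mapsto x^\pm_{(c+s)\bmod m}$. It permutes the $m$ axes by the $s$-th power of an $m$-cycle. Thus $\deg R=(-1)^{(m-1)s}=-1$.

For $y\in\Sigma$ and $c\in\mathbb Z$, let $t_c(y)$ be the weight of $y$ in rank $c\bmod m$. Put $\beta(y)=-k\sum_{c=1}^s t_{-c}(y)$. This is the time at which $\gamma_y$ first reaches rank at least $-s$, so
$$\gamma_{Ry}(\theta)=\gamma_y(\theta+\beta(y))+s\mathbf 1 .$$
We claim that
$$\Psi(Ry,0)=\Psi(y,\beta(y)-1).$$
Write $\beta=\beta(y)$, and recall that $\varphi$ commutes with translations. Round $i$ on the left uses the measures $\varphi(y_{\beta+i-1})$ translated by $si$. For $i<k$, this is round $i+1$ on the right. For $i=k$, it is $\varphi(y_{\beta-1})$ translated by $m+sk=n$, which modulo $n$ is round $1$ on the right. This proves the claim.

Therefore $f\circ R$ is homotopic to $f$, through the maps $y\mapsto F(y,\lambda(\beta(y)-1))$ for $0\le\lambda\le1$. It follows that $\deg f=-\deg f$, which is impossible for an odd degree. ∎

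## 7. Fair splitting: proof of Theorem 4

**Prime $q=p$.** Let the path be $[n]$ and put $h=t(p-1)$. If $n=h$, take empty sets. Otherwise put $k=\lceil(n-h)/p\rceil$ and $n'=pk+h$, so that $n\le n'<n+p$.

For a cell of $H=H_p(\mathcal A_1(n',k,p))$, let $Y_i$ be the union of the sets in its $i$-th support. The sets $Y_1,\dots,Y_p$ are disjoint, and each contains a $p$-stable $k$-set of the path. They therefore leave at most $h$ points of $[n']$ uncovered. Call $V_j$ *good* for the cell if exactly $p-1$ of its points are uncovered and the numbers $|Y_i\cap V_j|$ differ by at most one.

Suppose every $V_j$ is good for some cell. Then exactly $h$ points are uncovered, so each $Y_i$ is itself a $p$-stable $k$-set. It has at most one point outside $[n]$. The sets $S_i=Y_i\cap[n]$ then satisfy the theorem.

Suppose instead that no such cell exists. For every cell there is then a $V_j$ that is not good and has at most $p-1$ uncovered points. Indeed, either all parts have exactly $p-1$ uncovered points, or some part has fewer.

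Label the cell $(j,i)$, where $j$ is the least such index and $i$ minimizes $|Y_i\cap V_j|$. Labelling by a smallest part follows an idea of [M2]. We choose $i$ as a $\mathbb Z/p$-equivariant function of the tuple $(Y_1\cap V_j,\dots,Y_p\cap V_j)$ alone. This is possible because the tuple has a free orbit. If it did not, all its entries would be empty, which would force $|V_j|=p-1$ and make $V_j$ good.

*Claim: no chain of cells carries all the labels $(j,1),\dots,(j,p)$.*

Suppose that cells $\sigma_0<\dots<\sigma_{p-1}$ carry them. Their tuples in $V_j$ are nested and distinct. So $\sigma_a$ leaves exactly $p-1-a$ points of $V_j$ uncovered, and each step covers one more point.

Let $c_i=|Y_i\cap V_j|$ at $\sigma_0$, and let $c=\max_ic_i$. Let $\sigma_a$ be the first cell whose label $(j,i)$ has $c_i=c$. At $\sigma_a$ all the counts are at least $c$. The $a$ earlier labels are distinct, and each has $c_i<c$. Therefore
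$$\sum_i(c-c_i)\le a\le|\{i:c_i<c\}| .$$
This forces $c-c_i\le1$ for all $i$. So $V_j$ is good for $\sigma_0$, a contradiction that proves the claim.

The labels thus define an equivariant simplicial map from the barycentric subdivision of $H$ to the join of $t$ copies of $\partial\Delta^{p-1}$. This join is a free $\mathbb Z/p$-complex of dimension $h-1$, contradicting Corollary 9 and Lemma 5.

**Composite $q=gb$.** We use the reduction of [AM]. First apply the theorem for $g$, obtaining sets $D_1,\dots,D_g$. Each satisfies
$$|D_i\cap V_j|\ge\lfloor(|V_j|-g+1)/g\rfloor\ge b-1 .$$
Regard each $D_i$ as a path and apply the theorem for $b$. The resulting $q$ sets are $q$-stable. They miss exactly $(g-1)+g(b-1)=q-1$ points of each $V_j$.

For fixed $j$, the numbers $|D_i\cap V_j|-(b-1)$ lie in a set $\{w,w+1\}$. The final counts therefore lie between $\lfloor w/b\rfloor$ and $\lceil(w+1)/b\rceil=\lfloor w/b\rfloor+1$. The same argument applies to the total sizes. ∎

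## 8. A colourful theorem, and the remaining cases

Meunier [M2] proved the following statement for the family of all $k$-subsets of $[n]$.

**Theorem 11.** Let $p$ be prime and $n\ge pk$. Every proper colouring of $\mathrm{KG}^p(\mathcal A_1(n,k,p))$, with any number of colours, contains a complete $p$-partite $p$-uniform subhypergraph on $n-p(k-1)$ vertices whose part sizes differ by at most one and in which no colour is repeated within a part.

*Proof.* We use the labelling method of [M2, Al]. Put $m=n-pk$. For a cell of $H_p(\mathcal A_1(n,k,p))$, let $C_1,\dots,C_p$ be the colour sets of its supports. Put
$$c=\min_j|C_j|,\qquad \lambda=pc+|\{j:|C_j|>c\}| .$$
The cell contains a subhypergraph of the required kind on $\lambda$ vertices. If $\lambda\ge m+p$, we finish by deleting vertices from largest parts.

Otherwise $p\le\lambda<m+p$ for every cell. Let $\bar C$ be the tuple obtained by replacing each $C_j$ of size greater than $c$ by $\emptyset$. Since the colouring is proper, $\bar C$ has a free $\mathbb Z/p$-orbit. So we can choose $\varepsilon(\bar C)\in\mathbb Z/p$ equivariantly.

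Comparable cells with the same $\lambda$ have the same $\bar C$. Hence $(\varepsilon,\lambda)$ defines an equivariant simplicial map from the barycentric subdivision to the join $(\mathbb Z/p)^{*m}$. This join has dimension $m-1$, contradicting Corollary 9 and Lemma 5. ∎

The remaining cases of the cyclic conjecture need a further idea, because Corollary 9 is false with $\mathcal A_0$ in place of $\mathcal A_1$. Take $s\ge3$, $k\ge2$ and $n=sk+1$. The $s$-stable $k$-sets are then the arcs of length $k$ in the cyclic order $0,s,2s,\dots$ on $\mathbb Z/n$. In a cell of $H_s(\mathcal A_0)$, the arcs of one support cover at most $k+1$ points, so they overlap. The cyclic order of the $s$ supports is therefore constant on each component. A transposition changes this order, so no connected $\mathfrak S_s$-space maps equivariantly to $H_s(\mathcal A_0)$.
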